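\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\newtheorem*{Maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\theoremstyle{remark}
\newtheorem*{Not}{Notation}

\title{Regularity of the cohomology of $p$-adic analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an orientable compact $p$-adic analytic group of dimension $d$. We prove Benson's conjecture that the mod $p$ cohomology algebra of $G$ has Castelnuovo--Mumford regularity $d$, and we compute the local cohomology groups in which this value is attained. It follows that the strong form of Benson's Regularity Conjecture fails, at every prime $p$, for a finite group of order $p^8$.
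\end{abstract}

\maketitle

\section{Introduction}

The mod $p$ cohomology of a finite group is a finitely generated algebra, so it can be studied with the tools of commutative algebra. Quillen showed that its Krull dimension and its minimal primes are governed by the elementary abelian $p$-subgroups \cite{Quillen}. Finer information is held by the local cohomology groups $H^{i,j}$, where $i$ is the homological degree and $j$ is the internal degree. The largest value of $i+j$ for which $H^{i,j}\neq 0$ is the \emph{regularity}. Together with a system of parameters, it bounds the degrees of the generators and of the relations.

Benson made several conjectures about this invariant in \cite{Benson}. The regularity should be $0$ for a finite group, and it should be $d$ for an orientable compact $p$-adic analytic group of dimension $d$. For a finite group of $p$-rank $r$ he also proposed a \emph{strong form}, which adds that $H^{i,-i}=0$ for all $i<r$ (see also \cite{GreenKing,Kuhn}).

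In this paper we decide the last two conjectures. Say that two elementary abelian $p$-subgroups of rank $i$ of a group $G$ are \emph{linked} if their intersection has rank at least $i-1$. Linking and conjugation generate an equivalence relation. We call an equivalence class \emph{closed} if all of its members are maximal elementary abelian $p$-subgroups, and we write $c_i(G)$ for the number of closed classes of rank $i$.

\begin{Maintheorem}
Let $p$ be a prime and let $G$ be a compact $p$-adic analytic group of dimension $d\geq 0$.
\begin{enumerate}
\item[(a)] $H^{i,j}(H^*(G;\F_p))=0$ whenever $i+j>d$.
\item[(b)] If $G$ is orientable, then $\dim H^{i,d-i}(H^*(G;\F_p))=c_i(G)$ for all $i$. In particular, $\reg H^*(G;\F_p)=d$.
\end{enumerate}
\end{Maintheorem}

Orientability is defined in Section \ref{sec:prelim}. It holds for finite groups, for pro-$p$ groups, and whenever $p=2$. It cannot be dropped from (b): for $p$ odd, the dihedral group $\Z_p\rtimes C_2$ has cohomology $\F_p$. For $d=0$, part (b) turns the strong form into a question about subgroups, with the following outcome.

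\begin{Cor}\label{cor:strong}
For every prime $p$ there is a group of order $p^8$ and $p$-rank $6$ whose cohomology has $H^{5,-5}\neq 0$. Hence the strong form of the Regularity Conjecture is false. It is true for all finite groups of $p$-rank at most $4$.
\end{Cor}

The closest earlier result is the following theorem of P.~Symonds.

\begin{Thm}[\cite{SymondsReg}]
The mod $p$ cohomology algebra of a finite group has regularity $0$.
\end{Thm}

Symonds works with smooth actions on manifolds, and he also obtains versions for compact Lie groups and for discrete virtual Poincar\'e duality groups. A $p$-adic analytic group comes with no such action. In \cite{SymondsRank} he points out that a regularity bound for virtual Poincar\'e duality pro-$p$ groups is missing, and he proves his finiteness theorem for pro-$p$ groups of bounded rank by another route (see also \cite{SymondsProf}). Theorem \ref{thm:vpd} below supplies this bound. The strong form was proved by Benson when the depth is at least $r-2$ \cite{Benson}, and it was verified by Green and King for the groups of order less than $256$ \cite{GreenKing}. As far as we know, both conjectures had remained open. For $p=2$ our counterexample has order exactly $256$.

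Our starting point is the method of Garaialde Oca\~na and Gonz\'alez-S\'anchez \cite{GG}. They obtain a powerful $p$-central subgroup with the $\Omega$-extension property as a quotient of a uniform pro-$p$ group. They find the cohomology classes they need on this subgroup, and carry them to the whole group with the Evens norm. We apply this method to the finite quotients of $G$, but we take the norm of a splitting of complexes instead of a cohomology class (Proposition \ref{prop:M}). As a result, the cochains of an open uniform subgroup become an equivariant retract of the cochains of a finite complex (Proposition \ref{prop:retract}), and this replaces the missing manifold. In Section \ref{sec:count} we compute the extremal local cohomology for finite complexes, and in Section \ref{sec:proof} we put the two parts together.

\begin{Not}
We write $k=\F_p$ and $H^*(G)=H^*(G;k)$. The cohomology of a profinite group is continuous cohomology, and \emph{elementary abelian} always refers to the prime $p$. For a finite group $\Gamma$, we let $D(\Gamma)$ be the bounded derived category of finitely generated $k\Gamma$-modules, and $C^\vee$ the $k$-dual of a complex $C$. Cellular chains and cochains have coefficients in $k$, and $C_n(X)$ is placed in cohomological degree $-n$.

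For a graded module $R$ over a connected Noetherian graded-commutative $k$-algebra with maximal ideal $\mathfrak m$, we write $H^{i,j}(R)$ for the part of degree $j$ of $H^i_{\mathfrak m}(R)$. These groups do not change under restriction of scalars, provided that $R$ remains finitely generated. We use this without further comment.
\end{Not}

\section{Uniform groups and local cohomology}\label{sec:prelim}

We first recall the groups studied in \cite{Weigel} and \cite{GG}. For a finite $p$-group $P$, the subgroup generated by the elements of order $p$ is denoted by $\Omega_1(P)$.

\begin{Defi}
A finite $p$-group $P$ is \emph{$p$-central} if $\Omega_1(P)\leq Z(P)$. It has the \emph{$\Omega$-extension property} if $P\cong H/\Omega_1(H)$ for some $p$-central group $H$.
\end{Defi}

\begin{Thm}\label{thm:uniform}
Let $G$ be a compact $p$-adic analytic group of dimension $d$. Then $G$ has finitely many conjugacy classes of elementary abelian subgroups, and it has an open normal uniform pro-$p$ subgroup $N$. The group $N$ is torsion-free. Put $N_t=N^{p^t}$ and $P_t=N/N_t$.
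\begin{enumerate}
\item[(a)] For $t\geq 1$, the group $\Omega_1(P_t)=N_{t-1}/N_t$ is central in $P_t$ and elementary abelian of rank $d$. Thus $P_t=P_{t+1}/\Omega_1(P_{t+1})$ is a powerful $p$-central group with the $\Omega$-extension property.
\item[(b)] $H^*(N)$ is an exterior algebra on $d$ generators of degree one.
\end{enumerate}
\end{Thm}

\begin{proof}
See \cite[Chapters 3, 4 and 8]{DDMS}; the statement on conjugacy classes follows from the corresponding one for a Sylow pro-$p$ subgroup. Part (b) is due to Lazard \cite{Lazard}; see also \cite{SW}.
\end{proof}

The group $G$ is \emph{orientable} if it acts trivially on the line $H^d(N)$. Equivalently, the determinant of its adjoint representation is trivial modulo $p$.

\begin{Thm}[Greenlees]\label{thm:greenlees}
Let $\Gamma$ be a finite group and let $C$ be a bounded complex of finitely generated $k\Gamma$-modules. There is a spectral sequence, natural in $C$,
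\[
E_2^{i,j}=H^{i,j}(H^*(\Gamma;C))\Longrightarrow H_{-i-j}(\Gamma;C),
\]
whose differential $d_n$ has bidegree $(n,1-n)$.
\end{Thm}

\begin{proof}
See \cite{Greenlees}. The spectral sequence comes from tensoring the coefficients with a fixed stable Koszul complex, so the construction given there for modules applies to bounded complexes.
\end{proof}

We abbreviate
\[
L^i_\Gamma(C)=H^{i,-i}(H^*(\Gamma;C)).
\]
If $H^*(\Gamma;C)$ has Krull dimension at most $i$, the spectral sequence has an edge map $L^i_\Gamma(C)\to H_0(\Gamma;C)$. This map is injective if the local cohomology is concentrated in homological degrees $i-1$ and $i$. It is bijective if the local cohomology is concentrated in degree $i$.

Let $E\leq\Gamma$ be elementary abelian of rank $i$. The algebra $H^*(E)$ is Cohen--Macaulay of dimension $i$, so $L^i_\Gamma(k[\Gamma/E])=L^i_E(k)$ is one-dimensional. A morphism $f\colon k\to C$ in $D(E)$ corresponds to a morphism $k[\Gamma/E]\to C$ in $D(\Gamma)$. We write
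\[
\ell(E,f)\subseteq L^i_\Gamma(C)
\]
for the image of the induced map. It has dimension at most one. By Shapiro's lemma it depends only on the map $L^i_E(k)\to L^i_E(C)$ induced by $f$.

\section{Finite quotients of $p$-adic analytic groups}\label{sec:quotients}

In this section $G$ and $N$ are as in Theorem \ref{thm:uniform}, and we set $Q=G/N$ and $G_t=G/N_t$. We begin with a finite complex on which the normal subgroup $P_t$ of $G_t$ acts freely. The passage from $P_t$ to $G_t$ uses Serre's coinduced space \cite{Serre}. On cochains this is tensor induction, the operation underlying the Evens norm \cite{Evens}.

\begin{Prop}\label{prop:M}
For each $t\geq 1$ there is a finite $G_t$-CW complex $M$ such that
\begin{enumerate}
\item[(a)] $P_t$ acts freely on $M$;
\item[(b)] $M^E$ is non-empty and connected for every $E\leq G_t$ with $E\cap P_t=1$;
\item[(c)] the unit $\eta\colon k\to C^*(M)$ has a left inverse $\sigma$ in $D(G_{t+1})$.
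\end{enumerate}
\end{Prop}

\begin{proof}
Put $P=P_t$ and $\Omega=\Omega_1(P)$. Let $\chi_1,\dots,\chi_d$ be a basis of the group of complex characters of $\Omega$, and let $V_j=\Ind_\Omega^P\chi_j$. As $P$ is $p$-central, $\Omega$ acts on $V_j$ through the scalar character $\chi_j$. So $\Omega$ acts freely on the product of unit spheres
\[
M_0=S(V_1^{\oplus n})\times\dots\times S(V_d^{\oplus n})
\]
for every $n\geq1$. Since $\Omega$ contains all the elements of order $p$, the action of $P$ is free too. We fix an equivariant triangulation of $M_0$ \cite{Illman}.

Let $e_j\in H^*(P)$ be the Euler class of $V_j$. By the $\Omega$-extension property, every elementary abelian subgroup of $P_{t+1}$ maps trivially to $P$. So the inflation of $e_j$ to $P_{t+1}$ restricts to zero on all such subgroups, and it is nilpotent by Quillen's theorem \cite{Quillen}. Choose $n$ so that the inflations of all the $e_j^n$ vanish. If $V_j^{\oplus n}$ has complex dimension $m$, there is a triangle
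\[
k\longrightarrow C^*(S(V_j^{\oplus n}))\longrightarrow k[1-2m]\longrightarrow k[1]
\]
whose last map is $\pm e_j^n$. It therefore splits in $D(P_{t+1})$. Taking the tensor product over $j$, we get a left inverse of $k\to C^*(M_0)$ in $D(P_{t+1})$.

Now let
\[
M=\Map_{P_t}(G_t,M_0)=\Map_{P_{t+1}}(G_{t+1},M_0)\cong M_0^{|Q|},
\]
with the barycentric subdivision of the product cell structure. Evaluation at $1$ is a $P$-map $M\to M_0$, which gives (a). If $E\cap P=1$, then $P$ acts freely on $G_t/E$. Hence $M^E\cong M_0^{|Q|/|E|}$, which gives (b).

Up to the subdivision quasi-isomorphism, $C^*(M)$ is the complex tensor induced from $C^*(M_0)$. By the K\"unneth theorem, tensor induction preserves quasi-isomorphisms. It thus defines a non-additive functor $D(P_{t+1})\to D(G_{t+1})$, and this functor takes the unit of $C^*(M_0)$ to $\eta$. Applying it to the left inverse found above proves (c).
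\end{proof}

For a bounded complex $C$ of finite discrete $kG$-modules, let $B(C)$ be the total complex of continuous $N$-equivariant maps $G^{\bullet+1}\to C$. It is a complex of $kQ$-modules that computes $H^*(N;C)$, and $H^*(Q;B(C))=H^*(G;C)$. If $N_t$ acts trivially on $C$, the maps that factor through $G_t^{\bullet+1}$ form a subcomplex $B_t(C)$, which computes $H^*(P_t;C)$. Both functors preserve quasi-isomorphisms.

We put $B=B(k)$ and $B_t=B_t(k)$, so that $B=\bigcup_tB_t$. Since $H^*(N)$ is finite-dimensional, we may regard $B$ as an object of $D(Q)$. In particular, $H^*(G)$ is a finitely generated $H^*(Q)$-module.

\begin{Lem}\label{lem:st}
There are integers $t\geq s\geq 1$ with the following properties.
\begin{enumerate}
\item[(a)] The inclusion $B_s\to B$ has a right inverse $\rho$ in the derived category of $kQ$-modules.
\item[(b)] Elementary abelian subgroups of $G$ with conjugate images in $G_s$ are conjugate in $G$.
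\item[(c)] If $\widetilde E\leq G_t$ is elementary abelian and $\widetilde E\cap P_t=1$, then its image in $G_s$ is the image of an elementary abelian subgroup of $G$.
\end{enumerate}
\end{Lem}

\begin{proof}
Take a quasi-isomorphism $R\to B$, where $R$ is a bounded above complex of finitely generated free $kQ$-modules. As $B$ is zero in negative degrees, the image of this map is finite-dimensional. So the map lands in $B_s$ for all large $s$, and this proves (a).

By compactness, two finite subgroups whose images are conjugate in every $G_s$ are conjugate in $G$. There are only finitely many classes to separate, so (b) holds for all large $s$.

Fix such an $s$. Let $S_{j,t}$ be the finite set of homomorphisms $(\Z/p)^j\to G_t$ that remain injective in $Q$. These sets are empty for $p^j>|Q|$. For each $j$ they form an inverse system, whose limit consists of embeddings $(\Z/p)^j\to G$. For large $t$, the image of $S_{j,t}$ in $S_{j,s}$ equals the image of the limit, and (c) follows.
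\end{proof}

From now on we fix these $s$ and $t$, together with the complex $M$ of Proposition \ref{prop:M}. Let $Y=M/P_t$, a finite $Q$-CW complex. Since $P_t$ acts freely on $M$, the inclusion
\[
C^*(Y)=C^*(M)^{P_t}\longrightarrow B_t(C^*(M))
\]
is a quasi-isomorphism. We treat it as an identification.

\begin{Prop}\label{prop:retract}
The morphisms
\begin{align*}
u&\colon B\xrightarrow{\ \rho\ }B_s\subseteq B_t\xrightarrow{\ B_t(\eta)\ }B_t(C^*(M))=C^*(Y),\\
v&\colon C^*(Y)=B_t(C^*(M))\subseteq B(C^*(M))\xrightarrow{\ B(\sigma)\ }B
\end{align*}
satisfy $vu=\id$ in $D(Q)$. Hence $B^\vee$ is a retract of $C_*(Y)$.
\end{Prop}

\begin{proof}
Since $\sigma\eta=\id$, the composite $vu$ is $\rho$ followed by the inclusion $B_s\subseteq B$.
\end{proof}

\section{Counting components with a spectral sequence}\label{sec:count}

In this section $\Gamma$ is a finite group and $M$ is a finite $\Gamma$-CW complex. Let $\cF$ be the family of elementary abelian subgroups $E\leq\Gamma$ with $M^E\neq\emptyset$. We define classes and closed classes in $\cF$ as in the Introduction, with maximality understood inside $\cF$.

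\begin{Thm}\label{thm:complex}
\leavevmode
\begin{enumerate}
\item[(a)] $H^{i,j}(H^*(\Gamma;C_*(M)))=0$ whenever $i+j>0$.
\item[(b)] Suppose that $M$ is non-empty and that $M^E$ is connected for all $E\in\cF$. For $E\in\cF$ of rank $i$, let $\ell(E)=\ell(E,m)$, where $m\colon k\to C_*(M)$ is given by a vertex of $M^E$. Then $\ell(E)$ depends only on the class of $E$, and it is non-zero exactly when this class is closed. Moreover, $L^i_\Gamma(C_*(M))$ is the direct sum of these lines, one for each closed class of rank $i$.
\end{enumerate}
\end{Thm}

Part (a) is the theorem of \cite{SymondsReg} in a form dual to the original one, and we prove it along the way to (b). The reduction to elementary abelian stabilizers is due to Quillen \cite{Quillen}. The filtration by their rank is Duflot's \cite{Duflot}, and it is the main tool of \cite{SymondsReg} and \cite{Cameron}. The idea of applying it to chains, where no smoothness is needed, comes from Allday, Franz and Puppe \cite{AFP}.

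Embed $\Gamma$ in a unitary group $U=U(n)$. Let $T\leq U$ be the group of diagonal matrices of order dividing $p$, and put
\[
F=U/T,\qquad W=M\times F.
\]
We use a $(\Gamma\times T)$-equivariant triangulation of $U$. All the stabilizers $\Gamma_w$ of points of $W$ are elementary abelian. Let $W_j$ be the subcomplex of points whose stabilizer has rank at least $j$. Thus $W_j=W$ for $j\leq 0$ and $W_j=\emptyset$ for $j>n$. For $a\leq b$ we write
\[
\cH(a,b)=H^*(\Gamma;C_*(W_a,W_b)).
\]

\begin{Lem}\label{lem:duflot}
\leavevmode
\begin{enumerate}
\item[(a)] The module $\cH(j,j+1)$ is zero or Cohen--Macaulay of dimension $j$.
\item[(b)] For $a\leq b\leq c$, the sequence $0\to\cH(b,c)\to\cH(a,c)\to\cH(a,b)\to0$ is exact.
\item[(c)] $H^{i,j}(\cH(a,b))=0$ unless $a\leq i<b$ and $i+j\leq 0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $X_j$ be the preimage of $W_j$ in $M\times U$, and let $C=C_*(X_j,X_{j+1})$. This complex is free over $kT$ and over $k\Gamma$. Invariants and coinvariants of free modules are naturally isomorphic, so
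\[
\cH(j,j+1)\cong H^*(\Gamma\times T;C)\cong H^*(T;C_*(X_j/\Gamma,X_{j+1}/\Gamma)).
\]
The first isomorphism is $H^*(\Gamma)$-linear and the second is $H^*(T)$-linear. The middle module is thus finitely generated over both algebras, and it suffices to study the right-hand side.

The stabilizer in $T$ of a point of $(M\times U)/\Gamma$ is isomorphic to the stabilizer in $\Gamma$ of a corresponding point of $W$. Hence $C_*(X_j/\Gamma,X_{j+1}/\Gamma)$ is the direct sum of subcomplexes $C(A)$, where $A\leq T$ has rank $j$ and $C(A)$ is spanned by the cells with stabilizer $A$. Write $T=A\times A'$. Then $A$ acts trivially on $C(A)$ and $A'$ acts freely, so
\[
H^*(T;C(A))\cong H^*(A)\otimes H^*(A';C(A)),
\]
and the second factor is finite-dimensional. This module is free of finite rank over a polynomial subalgebra of $H^*(A)$ on $j$ generators, which proves (a).

(b) We use induction on $c-a$, and we may assume that $a<b<c$. By induction and (a), the module $\cH(a,b)$ has dimension less than $b$. Likewise, $\cH(b,c)$ is filtered by Cohen--Macaulay modules of dimension at least $b$, so it has no non-zero submodule of smaller dimension. The connecting map $\cH(a,b)\to\cH(b,c)$ is therefore zero.

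(c) By (b), it suffices to treat $\cH(a,a+1)$. By (a), its local cohomology lies in homological degree $a$. Theorem \ref{thm:greenlees} then gives
\[
H^{a,j}(\cH(a,a+1))\cong H_{-a-j}(\Gamma;C_*(W_a,W_{a+1})),
\]
which vanishes for $a+j>0$.
\end{proof}

\begin{Lem}\label{lem:edge}
The space $L^i_\Gamma(C_*(W))$ has a basis indexed by the components of $W_{i-1}/\Gamma$ that meet $W_i/\Gamma$ but not $W_{i+1}/\Gamma$. If $E$ has rank $i$ and fixes a vertex $w$, then $\ell(E,w)$ is spanned by the basis element of the component of $w$, and it is zero if this component meets $W_{i+1}/\Gamma$.
\end{Lem}

\begin{proof}
Write $L(a,b)=H^{i,-i}(\cH(a,b))$ and let $c>\max(n,i)$. We apply local cohomology to the sequences of Lemma \ref{lem:duflot}(b) and use Lemma \ref{lem:duflot}(c).

The module $\cH(-1,i-1)$ has no local cohomology in degrees $i-1$ and $i$. The module $\cH(i+1,c)$ has $H^{i,-i}=H^{i+1,-i}=0$. So the natural maps are isomorphisms
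\[
L^i_\Gamma(C_*(W))\xleftarrow{\ \cong\ }L(i-1,c)\xrightarrow{\ \cong\ }L(i-1,i+1).
\]
Since $\cH(i-1,i)$ has no local cohomology in degree $i$, the map $L(i,i+1)\to L(i-1,i+1)$ is surjective. The edge maps of Theorem \ref{thm:greenlees} give a commutative square
\[
\begin{array}{ccc}
L(i,i+1)&\longrightarrow&L(i-1,i+1)\\
\downarrow&&\downarrow\\
H_0(W_i/\Gamma,W_{i+1}/\Gamma)&\longrightarrow&H_0(W_{i-1}/\Gamma,W_{i+1}/\Gamma).
\end{array}
\]
The left map is bijective and the right map is injective. This identifies $L^i_\Gamma(C_*(W))$ with the image of the bottom map, which has the stated basis. The last assertion follows from the naturality of the edge map for $k[\Gamma/E]\to C_*(W_i,W_{i+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
The map $H^*(BT)\to H^*(F)$ is surjective, because $H^*(BT)$ is free over $H^*(BU)$ (see \cite{Quillen}). It factors through the $\Gamma$-equivariant cohomology of $F$. So a basis of $H^*(F)$ lifts to $H^*(\Gamma;C^*(F))$, and $C^*(F)$ is a direct sum of shifts of $k$ in $D(\Gamma)$. As $F$ is connected, the projection $C_*(W)\to C_*(M)$ is split, and its complement is a direct sum of shifts $C_*(M)[q]$ with $q>0$. Thus (a) follows from Lemma \ref{lem:duflot}(c). By (a), the complement has $L^i_\Gamma=0$, and so
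\[
L^i_\Gamma(C_*(W))\cong L^i_\Gamma(C_*(M)).
\]

It remains to match the components in Lemma \ref{lem:edge} with the classes in $\cF$. For $i=0$ this is clear, since $W$ is connected. Let $i\geq 1$.

An elementary abelian group $A$ fixes $gT\in F$ exactly when the columns of $g$ are eigenvectors for $A$. Such a point determines an ordering of the $n$ characters of $A$ on ${\mathbb C}^n$. The matrices that give a fixed ordering form a coset of $C_U(A)$, which is a product of unitary groups and hence connected. So for $A\in\cF$ the components of $W^A=M^A\times F^A$ correspond to the orderings. When $A$ has rank $i-1$, we call these components \emph{pieces}. The union of all pieces is $W_{i-1}$.

Let $E\in\cF$ have rank $i$. Two orderings for $E$ that differ by a transposition of distinct characters $\chi$ and $\chi'$ agree on $\ker(\chi^{-1}\chi')$, which has rank $i-1$. Hence $W^E$ lies in a single component of $W_{i-1}$. Let $\kappa(E)$ be the image of this component in $W_{i-1}/\Gamma$. Every component that meets $W_i/\Gamma$ has this form. If $A<E$ has rank $i-1$, then every ordering for $A$ is the restriction of an ordering for $E$, so every piece of $W^A$ meets $W^E$. It follows that $\kappa(E)$ depends only on the class of $E$.

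Conversely, let $w\in W_i$ lie in the same component of $W_{i-1}$ as $W^E$. We claim that every subgroup of rank $i$ of $\Gamma_w$ is equivalent to $E$. Choose distinct pieces $\Pi_0,\dots,\Pi_l$, belonging to subgroups $A_0,\dots,A_l$, and points
\[
w_0\in W^E\cap\Pi_0,\qquad w_h\in\Pi_{h-1}\cap\Pi_h\quad(1\leq h\leq l),\qquad w_{l+1}=w\in\Pi_l.
\]
Distinct pieces that meet belong to distinct subgroups, so every $\Gamma_{w_h}$ has rank at least $i$. All the subgroups of rank $i$ of one elementary abelian group are equivalent. Moreover, $\Gamma_{w_h}$ and $\Gamma_{w_{h+1}}$ both contain $A_h$ properly, so they contain linked subgroups of rank $i$. This proves the claim.

By the claim, $\kappa$ is injective on classes, and the class of $E$ is not closed if $\kappa(E)$ meets $W_{i+1}/\Gamma$. Conversely, suppose that a member $E'$ of this class is properly contained in some $E''\in\cF$. Then $\emptyset\neq W^{E''}\subseteq W^{E'}\cap W_{i+1}$, so $\kappa(E)$ meets $W_{i+1}/\Gamma$. Now (b) follows from Lemma \ref{lem:edge}.
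\end{proof}

\section{Proof of the Main Theorem and further questions}\label{sec:proof}

We return to the notation of Section \ref{sec:quotients}.

\begin{proof}[Proof of the Main Theorem]
The kernel $G^+$ of the action of $G$ on $H^d(N)$ is orientable and has index prime to $p$. By transfer, $H^*(G)$ is a direct summand of the finitely generated $H^*(G)$-module $H^*(G^+)$. So we may assume throughout that $G$ is orientable.

The cup product gives a pairing $B\otimes B\to B\to H^d(N)[-d]=k[-d]$ in $D(Q)$. It is perfect by Theorem \ref{thm:uniform}(b). Hence $B^\vee\cong B[d]$, and
\begin{equation}\label{eq:shift}
H^{i,j+d}(H^*(G))\cong H^{i,j}(H^*(Q;B^\vee)).
\end{equation}
By Proposition \ref{prop:retract}, $B^\vee$ is a retract of $C_*(Y)$. Part (a) now follows from Theorem \ref{thm:complex}(a).

For part (b), consider the maps induced by $v^\vee$ and $u^\vee$,
\[
L^i_Q(B^\vee)\xrightarrow{\ \alpha\ }L^i_Q(C_*(Y))\xrightarrow{\ \beta\ }L^i_Q(B^\vee),\qquad\beta\alpha=\id.
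\]
Since $P_t$ acts freely on $M$, we have $L^i_Q(C_*(Y))\cong L^i_{G_t}(C_*(M))$. By Proposition \ref{prop:M}, Theorem \ref{thm:complex}(b) applies to $G_t$ and $M$. The family $\cF$ consists of the elementary abelian subgroups $\widetilde E\leq G_t$ with $\widetilde E\cap P_t=1$. Under the isomorphism above, $\ell(\widetilde E)$ corresponds to the subspace defined by $k\xrightarrow{m}C_*(M)\to C_*(Y)$, where $m$ is a vertex fixed by $\widetilde E$. We identify each $\widetilde E\in\cF$, and each elementary abelian subgroup of $G$, with its isomorphic image in $Q$.

Let $E\leq G$ be elementary abelian of rank $i$. The complex of all maps $E^{\bullet+1}\to C$ is quasi-isomorphic to $C$. So restriction of cochains to $E^{\bullet+1}$ gives a morphism $r_E\colon B(C)\to C$ in the derived category of $kE$-modules, natural in $C$. Taking $C=k$, we put
\[
\ell(E)=\ell(E,r_E^\vee)\subseteq L^i_Q(B^\vee).
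\]
In the same way, each $\widetilde E\in\cF$ gives $r_{\widetilde E}\colon B_t(C)\to C$. For $C=C^*(M)$ this is the pull-back $C^*(Y)\to C^*(M)$.

\emph{Step 1. If $E$ and $\widetilde E\in\cF$ have the same image in $G_s$, then $\beta(\ell(\widetilde E))=\ell(E)$.}
The morphisms $r_E$ and $r_{\widetilde E}$ agree on $B_s$. Since $m^\vee\eta=\id$, naturality gives
\[
m^\vee\, r_{\widetilde E}\,u=(r_{\widetilde E}|_{B_s})\,\rho=(r_E|_{B_s})\,\rho=r_E.
\]
Dualizing proves the assertion. As $\beta$ is surjective, Lemma \ref{lem:st}(c) now shows that the subspaces $\ell(E)$ span $L^i_Q(B^\vee)$.

\emph{Step 2. If $\widetilde E$ is the image of $E$ in $G_t$, then $\alpha(\ell(E))=\ell(\widetilde E)$.}
By naturality, $r_Ev=\sigma r_{\widetilde E}$. So $\alpha(\ell(E))$ is defined by $k\xrightarrow{\sigma^\vee}C_*(M)\to C_*(Y)$. Both $\sigma^\vee$ and $m$ are right inverses in $D(E)$ of the augmentation $C_*(M)\to k$. Theorem \ref{thm:complex}(b), applied to the action of $E$ on $M$, shows that $L^i_E(C_*(M))$ is one-dimensional. Hence the augmentation induces an isomorphism on $L^i_E$. It follows that $\sigma^\vee$ and $m$ induce the same map on $L^i_E$, as required.

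Since $\alpha$ is injective, Steps 1 and 2 show that $\dim L^i_Q(B^\vee)$ is the number of closed classes of rank $i$ in $\cF$ that contain the image of an elementary abelian subgroup of $G$.

\emph{Step 3. This number is $c_i(G)$.}
The map $E\mapsto\widetilde E$ preserves rank, conjugacy, linking and proper inclusions. In the other direction, let $\widetilde E\in\cF$. By Lemma \ref{lem:st}(b) and (c), there is an elementary abelian subgroup $\lambda(\widetilde E)\leq G$, unique up to conjugacy, with the same image in $G_s$. It has the same rank as $\widetilde E$, and conjugate members of $\cF$ give conjugate subgroups.

If $\widetilde A<\widetilde E$, then $\lambda(\widetilde A)$ is conjugate to a proper subgroup of $\lambda(\widetilde E)$. So $\lambda$ takes linked subgroups to equivalent ones, and non-maximal subgroups to non-maximal ones. If $\widetilde E$ is the image of $E$, then $\lambda(\widetilde E)$ is conjugate to $E$. Therefore $E\mapsto\widetilde E$ is injective on classes, and the class of $E$ is closed if and only if the class of $\widetilde E$ is closed.

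By \eqref{eq:shift}, this proves the formula in (b). If $r$ is the largest rank of an elementary abelian subgroup of $G$, then every class of rank $r$ is closed. Thus $c_r(G)\geq1$ and $\reg H^*(G)=d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strong}]
Let $K=\F_{p^3}$, let $J\subset K$ be a two-dimensional $\F_p$-subspace, and let $G$ be the group of matrices
\[
(a,b,c)=\begin{pmatrix}1&a&c\\0&1&b\\0&0&1\end{pmatrix},\qquad a\in J,\quad b,c\in K.
\]
It has order $p^8$. The elements $(a,b,c)$ and $(a',b',c')$ commute if and only if $ab'=a'b$. So an element with $a\neq0$ has a centralizer of order $p^5$. The subgroup $\{a=0\}$ is elementary abelian of rank $6$, and it follows that $G$ has $p$-rank $6$.

The subgroup $E=\{b=0\}$ is normal and elementary abelian of rank $5$. Any subgroup $A<E$ of rank $4$ contains an element with $a\neq0$, so $C_G(A)=E$. Hence $E$ is maximal and is linked only to itself. Thus $\{E\}$ is a closed class, and $H^{5,-5}(H^*(G))\neq0$ by the Main Theorem.

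For the last assertion, suppose that a finite group of $p$-rank $r$ has a closed class of rank $i\leq3$, with $i<r$. We derive a contradiction. Let $S$ be a Sylow $p$-subgroup containing a member $E$ of the class, and let $E_1\leq S$ be elementary abelian of rank $r$.

If $i\leq1$, there is only one class of rank $i$, and it contains a proper subgroup of $E_1$. If $i=2$, a central subgroup of order $p$ of $S$ lies in both $E$ and $E_1$, by maximality. So $E$ is linked to a proper subgroup of $E_1$. In both cases the class is not closed.

Let $i=3$. As $S$ has rank at least $4$, it is neither cyclic nor a $2$-group of maximal class. It therefore has a normal subgroup $R\cong(\Z/p)^2$, and $|S:C_S(R)|\leq p$. For an elementary abelian $A\leq S$, the group $A^*=C_A(R)R$ is elementary abelian, and its rank is at least that of $A$. Since $C_E(R)$ has rank at least $2$, some subgroup of rank $3$ of $E^*$ is linked to $E$. The class is closed, so this subgroup is $E^*$ itself. But $E^*$ and $E_1^*$ both contain $R$. Hence $E^*$ is linked to a proper subgroup of $E_1^*$, a contradiction.
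\end{proof}

\begin{Rmk}
The counterexample can also be checked without Sections \ref{sec:quotients} and \ref{sec:count}, by an argument familiar from modular invariant theory (compare \cite{GJS}). Put $\Delta=G/E$. Transfer and restriction give maps of $H^*(G)$-modules
\[
H^*(E)_\Delta\longrightarrow H^*(G)\longrightarrow H^*(E)^\Delta,
\]
whose composite is the norm map. Its kernel and cokernel are Tate cohomology groups of $\Delta$. They are annihilated by the $\Delta$-traces of polynomial classes, so they are supported on the fixed spaces of the non-trivial elements of $\Delta$. These spaces have dimension $3$. The composite is thus an isomorphism on $H^5_{\mathfrak m}$. Top local cohomology is right exact, so $H^{5,-5}(H^*(E)_\Delta)=k$. This line is then a direct summand of $H^{5,-5}(H^*(G))$.
\end{Rmk}

The regularity statement extends beyond analytic groups. In the absence of $p$-central quotients, a highly connected complex can take the place of the product of spheres. The next theorem covers all virtual Poincar\'e duality pro-$p$ groups.

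\begin{Thm}\label{thm:vpd}
Let $G$ be a profinite group with an open normal subgroup $N$ of $p$-cohomological dimension $d$. Suppose that $H^*(N)$ is a finite-dimensional Poincar\'e duality algebra with top degree $d$. Then $\reg H^*(G)\leq d$, with equality if $G$ acts trivially on $H^d(N)$.
\end{Thm}

\begin{proof}
As before, we may assume that $G$ acts trivially on $H^d(N)$. Define $Q$ and $B$ as in Section \ref{sec:quotients}, so that \eqref{eq:shift} holds. The proof of Lemma \ref{lem:st}(a) gives an open normal subgroup $N'\leq N$ of $G$ such that $\rho$ exists for the quotient $G/N'$.

Let $M_0$ be the join of $d+2$ copies of $N/N'$. This is a finite free $N/N'$-complex, and its reduced cohomology is concentrated in degree $d+1$. The obstruction to splitting $k\to C^*(M_0)$ lies in $\operatorname{Ext}^{d+2}_N(\widetilde H^{d+1}(M_0),k)=0$. It therefore vanishes over $N/N''$ for some open normal subgroup $N''\leq N'$ of $G$.

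Tensor induction, as in Proposition \ref{prop:M}, gives a left inverse of the unit of $C^*(M)$, where $M=\Map_N(G,M_0)$. The proof of Proposition \ref{prop:retract} then shows that $B^\vee$ is a retract of $C_*(M/N)$. So $\reg H^*(G)\leq d$ by Theorem \ref{thm:complex}(a). Finally, $H_0(Q;B^\vee)=k$. By Theorem \ref{thm:greenlees}, some $L^i_Q(B^\vee)$ is non-zero, and equality holds.
\end{proof}

We close with two points that these results leave open. The first is the one $p$-rank not covered by Corollary \ref{cor:strong}, since direct products of our example with elementary abelian groups give counterexamples in every $p$-rank above $6$. By the Main Theorem it is a problem in pure group theory.

\begin{Que}
Is there a finite group $G$ of $p$-rank $5$ with $c_4(G)\neq0$?
\end{Que}

The second concerns the next diagonal of local cohomology. The groups with $i+j=d$ are determined by the conjugacy classes of elementary abelian subgroups and the inclusions between them. For $i+j=d-1$, the argument of Section \ref{sec:count} involves first homology groups as well as components.

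\begin{Que}
Can the groups $H^{i,d-i-1}(H^*(G))$ be described in terms of the elementary abelian subgroups of $G$ and the low-degree homology of their centralizers?
\end{Que}

\end{document}
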